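\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\mh}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[QUE along arbitrary curves]{Quantum unique ergodicity for Eisenstein series along arbitrary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be any smooth curve in the modular surface. We prove that the mass of the Eisenstein series $E(z,1/2+iT)$ equidistributes on almost all curves parallel to $\gamma$ at distance at most $w$, provided only that $Tw\to\infty$. In particular, QUE holds in every tube that is wide compared with the wavelength. On $\gamma$ itself, the mass is asymptotically at most twice the expected value. Both results are unconditional and best possible.
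\end{abstract}
\maketitle

\section{Introduction}
The quantum unique ergodicity (QUE) conjecture \cite{RS} predicts that eigenfunctions of high frequency on $\Gamma\backslash\mh$, $\Gamma=PSL_2(\mz)$, spread their mass evenly. For Hecke--Maass cusp forms this is a theorem of Lindenstrauss \cite{Li} and Soundararajan \cite{So}. For the Eisenstein series $E_T(z)=E(z,1/2+iT)$ it is due to Luo and Sarnak \cite{LS}. In that case it says that the mean value of $|E_T|^2$ over any fixed disc is asymptotic to
\[
\cL=\tfrac3\pi\log(\tfrac14+T^2).
\]

Following numerical work of Hejhal and Rackner \cite{HR}, Young \cite{Y1} asked what happens when the disc is replaced by a curve, or by a set that shrinks with $T$. His heuristics suggest that QUE persists almost down to the wavelength $1/T$. He proved that on segments of the imaginary axis the mean value of $|E_T|^2$ is asymptotic to $2\cL$, and he later treated other vertical geodesics \cite{Y2}. These proofs use the Fourier expansion at the cusp, and so depend on the special position of the curve.

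Here we treat every smooth curve. Let $\gamma$ be a smooth curve in $\mh$, parametrized by arc length $s$ on an open interval. Let $z(s,n)$ be the point at signed distance $n$ from $\gamma(s)$ along the normal geodesic. For a fixed smooth, compactly supported function $\psi$, put
\[
M_\psi(n)=\int\psi(s)\,|E_T(z(s,n))|^2\,ds.
\]
This is the mass of $E_T$ on the parallel curve at distance $n$.

\begin{theorem}\label{thm:main}
There is $w^*>0$, depending on $\gamma$ and $\psi$, such that if $w=w(T)\le w^*$ and $Tw\to\infty$, then
\[
\frac1w\int_0^w\Big|\frac{M_\psi(n)}{\cL}-\int\psi(s)\,ds\Big|^2dn\longrightarrow0\qquad(T\to\infty).
\]
\end{theorem}

Thus, for each test function, QUE holds on all but a proportion $o(1)$ of the individual curves that make up the tube. It follows that QUE holds in the tube itself. Taking $\gamma$ to be a circle, we obtain QUE in every annulus of fixed center and radius whose width is large compared with $1/T$. Our second theorem allows no exceptional curves.

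\begin{theorem}\label{thm:upper}
For every smooth curve $\gamma$ and every $\psi\ge0$,
\[
\limsup_{T\to\infty}\frac1{\cL}\int\psi(s)\,|E_T(\gamma(s))|^2\,ds\le2\int\psi(s)\,ds.
\]
\end{theorem}

Neither the condition $Tw\to\infty$ nor the constant $2$ can be improved, as the next statement shows. Its case $x=0$ is Young's theorem \cite[Theorem 1.2]{Y1}, of which we obtain a new proof.

\begin{proposition}\label{prop:mirror}
If $\gamma$ is the imaginary axis and $x\ge0$ is fixed, then
\[
M_\psi(x/T)/\cL\longrightarrow(1+J_0(2x))\int\psi(s)\,ds.
\]
\end{proposition}

It is useful to compare these results with what the usual methods give. For tubes, the spectral decomposition yields QUE when $w\ge T^{-1/6+\varepsilon}$ \cite[Proposition 1.6]{Y1}; see Humphries \cite{Hu} for an improvement in the case of discs. Even on the Lindel\"of hypothesis that argument stops at $w=T^{-1/2+\varepsilon}$ \cite[Section 5.1]{Y1}. For $M_\psi(0)$ on a general curve, the best earlier bounds known to us are the local ones of Burq, G\'erard and Tzvetkov \cite{BGT}. They give $O(T^{1/2}\cL)$, or $O(T^{1/3}\cL)$ if the curvature does not vanish. Bounds of size $T^\varepsilon$ for cusp forms on closed horocycles and on the imaginary axis are due to Ghosh, Reznikov and Sarnak \cite{GRS}, and Sun and Zhang \cite{SZ} recently deduced the asymptotic on the imaginary axis from the Lindel\"of hypothesis. On the flat torus, Bourgain and Rudnick \cite{BR} found the order of magnitude on all arcs of nonzero curvature. The quantum ergodic restriction theorems \cite{TZ,DZ} apply to general curves, but only after a set of eigenfunctions of density zero is discarded.

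We now describe the proof. The approximate functional equation writes $E_T$ as a sum of about $T$ plane waves, indexed by the points of a lattice. The waves that cross $\gamma$ transversally obey a conservation law in the variable $n$, an idea we take from the work of Christianson, Toth and Zelditch \cite{CTZ} on Cauchy data. The difficulty lies with the nearly tangent, or \emph{glancing}, waves. They carry almost none of the mass on the surface, so QUE says nothing about them, yet they could dominate on the curve; see Galkowski \cite{Ga}.

We divide the waves at an angle slightly larger than $T^{-1/5}$. For larger angles, the conservation law transports information from a tube of width slightly larger than $T^{-2/5}$. This is just within reach of spectral theory, thanks to a mean value theorem of Jutila \cite{Ju}. For smaller angles we estimate lattice sums over thin sectors. We start from the method of Titchmarsh \cite{Ti1} and Blomer \cite{Bl} for the Weyl bound for Epstein zeta functions. At each angle between $T^{-1/3}$ and $T^{-1/5}$ this gives $T^\varepsilon$, which narrowly fails. The missing power of $T$ comes from cancellation along suitable lattice lines in the dual sum. At the angle $T^{-1/3}$ we must also use the curvature of $\gamma$ or, where the curvature is small, its flatness.

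Two questions remain open. We do not obtain an asymptotic formula on a single prescribed curved arc; the obstruction is the oscillatory term in \eqref{eq:profile}. Nor do we prove the conjectures of \cite{Y1} on cusp forms, which have no comparable expansion in plane waves.

\section{Notation and standard results}
\subsection{Conventions}
We write $A\lle B$ for $A\ll_\varepsilon T^\varepsilon B$. A quantity is \emph{negligible} if it is $O(T^{-100})$. A \emph{weight} is a smooth function whose support and derivatives are bounded uniformly in $T$. By a partition of unity we may assume that $\psi$ has short support. All estimates are uniform over the curves parallel to $\gamma$ at a small distance. References to \cite{Y1} follow the numbering of its 2013 arXiv version.

\subsection{Plane waves}
Identify row vectors in $\mr^2$ with complex numbers. If $g\in SL_2(\mr)$ and $\Lambda=\mz^2g$, then $2\zeta(2s)E(gi,s)=\sum_{v\in\Lambda\setminus0}|v|^{-2s}$. The approximate functional equation (\cite[Theorem 5.3 and Proposition 5.4]{IK}, as in \cite[Section 2]{Bl}) gives, up to a negligible error,
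\begin{equation}\label{eq:afe}
E_T(gi)=\frac{\mathcal S+\epsilon_T\overline{\mathcal S}}{2\zeta(1+2iT)},\qquad \mathcal S=\sum_{v\in\Lambda\setminus0}|v|^{-1-2iT}V(|v|).
\end{equation}
Here $|\epsilon_T|=1$ and
\[
V(r)=\frac1{2\pi i}\int_{(1)}e^{u^2}\frac{\Gamma(\frac12+iT+u)}{\Gamma(\frac12+iT)}(\pi r^2)^{-u}\frac{du}u,\qquad r^jV^{(j)}(r)\ll_{j,A}(1+r^2/T)^{-A}.
\]
Recall that $1/\zeta(1+2iT)\ll\log T$. Moving the contour to $\re u=-1/4$ and using Weyl's bound, we find
\begin{equation}\label{eq:fullray}
\sum_{d\ge1}d^{-1-2iT}V(dr)=\zeta(1+2iT)+O(T^{-1/20})\qquad(1\ll r\ll T^{1/20}).
\end{equation}

A unit speed curve with signed geodesic curvature $\kappa$ has the form $g(s)i$, where $g^{-1}g'=\frac12\left(\begin{smallmatrix}1&\kappa\\-\kappa&-1\end{smallmatrix}\right)$. For $v\in\mz^2\setminus0$ write $v(s)=vg(s)=re^{i\phi}$. Then
\begin{equation}\label{eq:ode}
\frac d{ds}\log r^2=\cos2\phi,\qquad\frac{d\phi}{ds}=\frac{\kappa-\sin2\phi}2.
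\end{equation}
So the wave $r^{-1-2iT}$ is tangent to the curve when $\phi$ is a multiple of $\pi/2$.

\subsection{Lattices and exponential sums}
Our lattices $\Lambda$ lie in a fixed compact set, as do their rotations and their duals $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\mz\}$. Directions of lines are taken modulo $\pi$. We use three elementary facts.
\begin{enumerate}
\item[(L1)] A rectangle $B$ centered at $0$ contains $\gg\operatorname{area}(B)$ lattice points. It contains $\ll\operatorname{area}(B)$ of them unless they are collinear. Also $\#(2B\cap\Lambda)\ll\#(B\cap\Lambda)$.
\item[(L2)] An arc of directions of length $\Omega$ contains $O(1+\Omega P^2)$ primitive vectors of length $O(P)$.
\item[(L3)] For any $\vartheta$ and any sufficiently large $P$, there is a primitive vector $e$ with $|e|\le P$ and $\arg e=\vartheta+O(1/(P|e|))$.
\end{enumerate}

\begin{lemma}[van der Corput]\label{lem:vdc}
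For each $\mu>0$ there is $c(\mu)\in(0,1)$, nondecreasing in $\mu$, with the following property. Let $N\ge T^\mu$ and $N^{1/2}\le X\le T^2$. Let $f$ be a real function on an interval of length $O(N)$, with $|f^{(j)}|\asymp_jXN^{-j}$ for $2\le j\le 4+2/\mu$. Then the sum of $e^{if(m)}$ over any subinterval is $O(N^{1-c(\mu)})$.
\end{lemma}

This is the $j$th derivative test \cite[Theorem 5.13]{Ti2}, with $j$ chosen so that $XN^{-j}$ lies between $N^{-3/2}$ and $N^{-1/2}$. It implies that there is an absolute constant $c_0>0$ such that
\begin{equation}\label{eq:ray}
\frac1Q\sum_{d\ge1}\omega\Big(\frac{dr}Q\Big)d^{-2iT}\ll\min(r^{-1},T^{-c_0})
\end{equation}
for $r\gg1$, $T^{1/20}\le Q\lle T^{1/2}$ and any weight $\omega$ supported in $[1/2,2]$. Indeed, the trivial bound suffices if $r\ge T^{1/40}$, and otherwise the lemma applies.

\subsection{Mean values and microlocal QUE}
Let $u_j$ run over an orthonormal basis of Hecke--Maass cusp forms, with spectral parameters $t_j$. For $1\le K\le T$ we have
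\begin{equation}\label{eq:moments}
\sum_{t_j\le K}|L(\tfrac12+2iT,u_j)|^2\lle K^2+T^{2/3},\qquad\sum_{t_j\le K}|L(\tfrac12,u_j)|^4\lle K^2.
\end{equation}
The first bound is Jutila's theorem \cite{Ju}. The second follows from the spectral large sieve \cite[Chapter 3]{Mo}. We also need Iwaniec's bound \cite{Iw}
\begin{equation}\label{eq:iwaniec}
\int_{|t|\le T^{2/3}}|\zeta(\tfrac12+2iT+it)|^4dt\lle T^{2/3}.
\end{equation}
Finally, Jakobson \cite{Ja} proved QUE for the microlocal lifts of $E_T$. That is, the semiclassical measure of $\cL^{-1/2}E_T$, with parameter $1/T$, is the product of hyperbolic area and the uniform probability measure on unit covectors.

\section{QUE for wide tubes}
Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\int\chi=1$, and put $\chi_w(n)=w^{-1}\chi(n/w)$.

\begin{proposition}\label{prop:wide}
Fix $\delta>0$. Uniformly for $T^{-2/5+\delta}\le w\le w^*$, we have
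\[
\int\chi_w(n)M_\psi(n)\,dn=\Big(\int\psi+o(1)\Big)\cL.
\]
\end{proposition}

\begin{proof}
Take $\psi$ real, and define $\Phi\in C_c^\infty(\Gamma\backslash\mh)$ by $\langle f,\Phi\rangle=\iint f(z(s,n))\psi(s)\chi_w(n)\,ds\,dn$. We first recall why, for $K\ge0$,
\begin{equation}\label{eq:periods}
\sum_{K\le t_j\le K+1}|\langle u_j,\Phi\rangle|^2+\int_K^{K+1}|\langle E_t,\Phi\rangle|^2dt\ll1.
\end{equation}
This is the local estimate behind Zelditch's sum formula \cite{Ze}. By Minkowski's inequality we may replace $\Phi$ by the measure $\psi\,ds$ on one parallel curve. Apply the pre-trace formula with $h_0(t-K)+h_0(t+K)$, where $h_0\ge0$ is even, at least $1$ on $[-1,1]$, and has compactly supported Fourier transform. Only $O(1)$ elements of $\Gamma$ contribute. The kernel is positive definite on $\mh$, so each contributes at most as much as the identity. It is therefore enough to show that the spherical function
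\[
\frac1{2\pi}\int_0^{2\pi}(\cosh d+\sinh d\cos\vartheta)^{-1/2-it}d\vartheta
\]
has integral $O(1/t)$ against a weight in $d$, the signed distance from a given point of the curve. This follows from stationary phase in $(d,\vartheta)$, since the only critical points are $(0,\pm\pi/2)$ and they are nondegenerate.

Now apply the regularized Plancherel formula to $\langle|E_T|^2,\Phi\rangle$, as in \cite[Section 5.3]{Y1}. Since $\|\Delta^k\Phi\|_1\ll w^{-2k}$, the computation there gives the main term $\cL\langle1,\Phi\rangle+O(\log T/\log\log T)$. It also allows us to truncate the remaining terms
\[
\sum_j\langle|E_T|^2,u_j\rangle\langle u_j,\Phi\rangle+\frac1{4\pi}\int\langle|E_T|^2,E_t\rangle_{\rm reg}\langle E_t,\Phi\rangle\,dt
\]
at $t_j,|t|\lle1/w$. In this range, by the formulas in \cite[Sections 5.1 and 5.3]{Y1},
\begin{align*}
\langle|E_T|^2,u_j\rangle&\lle(Tt_j)^{-1/2}|L(\tfrac12,u_j)L(\tfrac12+2iT,u_j)|,\\
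\langle|E_T|^2,E_t\rangle_{\rm reg}&\lle(T(1+|t|))^{-1/2}|\zeta(\tfrac12+it)^2\zeta(\tfrac12+it+2iT)\zeta(\tfrac12+it-2iT)|.
\end{align*}
Cut the range $t_j\asymp K$ into unit intervals, and use \eqref{eq:periods} on each. By Cauchy's inequality and the fourth moment in \eqref{eq:moments},
\[
\sum_{t_j\asymp K}|L(\tfrac12,u_j)\langle u_j,\Phi\rangle|^2\ll\sum_{m\asymp K}\max_{|t_j-m|\le1}|L(\tfrac12,u_j)|^2\lle K^{3/2}.
\]
By Jutila's bound, this range contributes
\[
\lle(TK)^{-1/2}K^{3/4}(K+T^{1/3})\lle T^{-\delta}+T^{-1/15}.
\]
For the Eisenstein series with $1+|t|\asymp K$ we use \eqref{eq:periods}, \eqref{eq:iwaniec} and Weyl's bound for $\zeta(\frac12+it)$. They contribute $\lle(TK)^{-1/2}K^{1/3}K^{1/2}T^{1/3}\lle T^{-1/30}$.
\end{proof}

\section{The QUE theorem for curves}
In this section we deduce the results of the introduction from the following estimate. Its proof occupies Sections \ref{sec:sectors} and \ref{sec:glancing}, which use no spectral theory.

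\begin{proposition}\label{prop:glancing}
There is a small absolute constant $\nu>0$ such that, with $\theta_0=T^{-1/5+\nu/2}$,
\[
\int_{|\xi|\ge T(1-2\theta_0^2)}\Big|\int\varphi(s)E_T(z(s,n))e^{-is\xi}ds\Big|^2d\xi\ll1
\]
for each fixed $\varphi\in C_c^\infty$, uniformly for $|n|\le\theta_0^2$.
\end{proposition}

Put $w_0=T^{-2/5+\nu/2}$, so that $w_0\theta_0^{-2}\to0$. We may suppose that $\psi=\varphi^2$ with $\varphi$ smooth and real. Indeed, every real $\psi$ is a difference of two such squares, and every $\psi\ge0$ can be approximated from above by one. Write $\Psi=\int\psi$.

\subsection{A conservation law}
Let $f(s,n)=\cL^{-1/2}\varphi(s)E_T(z(s,n))$. Norms and inner products are now those of $L^2(\mr,ds)$, so $\|f\|^2=M_\psi(n)/\cL$. Let $m(n)$ be the integral of $\cL^{-1}(|E_T|^2+T^{-2}|\nabla E_T|^2)$ over $s\in\operatorname{supp}\varphi$. Proposition \ref{prop:wide} and Caccioppoli's inequality give
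\begin{equation}\label{eq:apriori}
\int_{-w}^wm(n)\,dn\ll w\qquad(w_0\le w\le w^*/4).
\end{equation}
The metric is $dn^2+a^2ds^2$ with $a(s,0)=1$. Hence
\[
\partial_n^2f+(T^2+\partial_s^2)f+\partial_s(p\,\partial_sf)=\rho,\qquad\|\rho\|\ll Tm(n)^{1/2}.
\]
Here $p$ has compact support in $s$ and equals $a^{-2}-1$ near the support of $\varphi$. It is $O(|n|)$, as are all its $s$-derivatives.

Let $D=-i\partial_s/T$ and $\lambda=T\sqrt{1-D^2}$. Suppose $b$ is a smooth real function supported where $1-x^2\ge\theta^2$, with $|b|\le1$ and $b'\ll\theta^{-2}$. Define
\[
B=\lambda^{-1}b(D),\quad u=Bf,\quad\cD_b(n)=\|b(D)f\|^2,\quad\cE_b(n)=\cD_b(n)+\|\partial_nu\|^2.
\]

\begin{lemma}\label{lem:energy}
Suppose that $w\ge w_0$, $Tw\theta\ge1$, and $w\theta^{-2}$ is sufficiently small. Then for $|n|\le w$,
\[
\cE_b(n)=2\int\chi_w(n')\cD_b(n')\,dn'+O\big(w\theta^{-2}+(Tw\theta)^{-2}\big).
\]
\end{lemma}

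\begin{proof}
Applying $B$ to the equation for $f$, we obtain
\begin{equation}\label{eq:u}
\partial_n^2u+\lambda^2u+\partial_s(p\,\partial_su)=\rho_1,\qquad\rho_1=B\rho+\big((\partial_sp)B+[p,\partial_sB]\big)\partial_sf.
\end{equation}
We have $\|B\|\le(T\theta)^{-1}$, and the Fourier multiplier $\partial_sB$ has Lipschitz constant $O(T^{-1}\theta^{-3})$. Therefore
\[
\|[p,\partial_sB]\|\ll T^{-1}\theta^{-3}\int|\xi\widehat p(\xi)|\,d\xi\ll|n|T^{-1}\theta^{-3}.
\]
For $|n|\le w$ it follows that $\|\rho_1\|$, $\|\nabla u\|$ and $T\|u\|$ are all $O(\theta^{-1}m(n)^{1/2})$.

Put $\widetilde\cE=\cE_b-\langle p\,\partial_su,\partial_su\rangle$. From \eqref{eq:u} we get the two identities
\begin{align*}
\partial_n\widetilde\cE&=2\re\langle\rho_1,\partial_nu\rangle-\langle(\partial_np)\partial_su,\partial_su\rangle,\\
\widetilde\cE-2\cD_b&=\tfrac12\partial_n^2\|u\|^2-2\langle p\,\partial_su,\partial_su\rangle-\re\langle\rho_1,u\rangle.
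\end{align*}
The first expression is $O(\theta^{-2}m(n))$. By \eqref{eq:apriori}, $\widetilde\cE$ varies by $O(w\theta^{-2})$ on $[-w,w]$. Integrating the second against $\chi_w$, with two integrations by parts, proves the lemma with $\widetilde\cE$ in place of $\cE_b$. In particular $\widetilde\cE\ll1$. Finally $\|\partial_su\|^2\le\theta^{-2}\cD_b$, so $\widetilde\cE=(1+O(w\theta^{-2}))\cE_b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
Take $\theta=\theta_0$, and choose $b=b_0\ge0$ equal to $1$ where $1-x^2\ge2\theta_0^2$. Proposition \ref{prop:glancing} shows that $\|f\|^2=\cD_{b_0}(n)+O(1/\cL)$ for $|n|\le w_0$. Lemma \ref{lem:energy} with $w=w_0$, followed by Proposition \ref{prop:wide}, now gives
\begin{equation}\label{eq:total}
\cE_{b_0}(n)=2\Psi+o(1)\qquad(|n|\le w_0).
\end{equation}
Since $\cD_{b_0}\le\cE_{b_0}$, Theorem \ref{thm:upper} follows on taking $n=0$.

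\subsection{Proofs of Theorem \ref{thm:main} and Proposition \ref{prop:mirror}}
Let $d\mathfrak a=dx/(\pi\sqrt{1-x^2})$. Fix $b\in C_c^\infty(-1,1)$ with $0\le b\le1$. For fixed small $w$, Jakobson's theorem gives
\begin{align*}
\lim_{T\to\infty}\int\chi_w\cD_b\,dn&=\iint\chi_w(n)\psi(s)\int_0^{2\pi}b(a\cos\vartheta)^2\frac{d\vartheta}{2\pi}\,ds\,dn\\
&=\Psi\int b^2d\mathfrak a+O_b(w).
\end{align*}
We insert this in Lemma \ref{lem:energy} and then let $w\to0$. The result is
\begin{equation}\label{eq:arcsine}
\cE_b(n)=2\Psi\int b^2d\mathfrak a+o(1)\qquad(|n|\le w_0).
\end{equation}
By Plancherel's theorem, $\cE_b(0)=\int b^2d\mathfrak e$ for a positive measure $\mathfrak e$ on $(-1,1)$ that does not depend on $b$. Thus $\mathfrak e\to2\Psi\mathfrak a$ vaguely.

Put $\epsilon_b=1-\int b^2d\mathfrak a$. For large $T$ we have $b\le b_0$, and so $0\le\cD_{b_0}-\cD_b\le\cE_{b_0}-\cE_b$. By \eqref{eq:total} and \eqref{eq:arcsine}, we deduce
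\[
\|f\|^2=\cD_b(n)+O(\epsilon_b)+o(1)\qquad(|n|\le w_0).
\]

Now fix $R>0$ and let $0\le n\le R/T$. In this range \eqref{eq:u} gives $\|\partial_n^2u+\lambda^2u\|\ll_{b,R}m(n)^{1/2}$. The integral of this bound over the range is $o(1)$, by \eqref{eq:apriori}. Duhamel's formula yields
\[
b(D)f=\cos(n\lambda)\,b(D)f|_{n=0}+\sin(n\lambda)\,\partial_nu|_{n=0}+o(1)
\]
in $L^2$. Taking the squared norm, we arrive at
\begin{equation}\label{eq:profile}
\frac{M_\psi(n)}\cL=\Psi+\re\int e^{2iTn\sqrt{1-x^2}}\,b(x)^2d\mathfrak m(x)+O(\epsilon_b)+o(1).
\end{equation}
Here $\mathfrak m$ is a complex measure, independent of $n$, with $|\mathfrak m|\le\mathfrak e/2$.

We use Wiener's argument to handle the integral in \eqref{eq:profile}. Its mean square over $0\le n\le R/T$ is
\[
\ll\iint\min\Big(1,\frac1{R|\sqrt{1-x^2}-\sqrt{1-y^2}|}\Big)\,b(x)^2b(y)^2\,d\mathfrak e(x)\,d\mathfrak e(y).
\]
Let $T\to\infty$ and then $\epsilon_b\to0$. Since $\mathfrak a$ has no atoms, we obtain
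\[
\lim_{R\to\infty}\limsup_{T\to\infty}\frac TR\int_0^{R/T}\Big|\frac{M_\psi(n)}\cL-\Psi\Big|^2dn=0.
\]
This holds uniformly when $\gamma$ is replaced by a nearby parallel curve, reparametrized by arc length. Indeed, these curves and their test functions form a compact family in the $C^\infty$ topology, so the convergence in Jakobson's theorem is also uniform. Covering $[0,w]$ by intervals of length $R/T$ proves Theorem \ref{thm:main}.

On the imaginary axis, $E_T(-\bar z)=E_T(z)$ gives $\partial_nu|_{n=0}=0$. Then $\mathfrak m=\mathfrak e/2$, and Proposition \ref{prop:mirror} follows from \eqref{eq:profile} and the formula $\int\cos(2x\sqrt{1-y^2})\,d\mathfrak a(y)=J_0(2x)$.

\section{Lattice sums in thin sectors}\label{sec:sectors}
Throughout this section $T^{1/20}\le Q\lle T^{1/2}$ and $0<\alpha\le\Theta$. Given weights $\omega$ on $[1/2,2]\times[-2,2]$ and $\eta$ on $\mr$, put
\begin{gather}
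A(v)=\omega\Big(\frac{|v|}Q,\frac{\arg v}\Theta\Big)|v|^{-2iT},\label{eq:A}\\
A_t(v)=A(v)\,\eta\Big(\frac{\arg v-t}\alpha\Big),\qquad S(t)=\frac1Q\sum_{v\in\Lambda}A_t(v).\notag
\end{gather}

\begin{proposition}\label{prop:sectors}
For each $0<\delta\le1/100$ there is $0<\nu<\delta/10$ such that
\[
\frac1\alpha\int|S(t)|^2dt\lle T^{-\nu}
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $T^{-1/3-\delta}\ll\Theta\le T^{-1/5+\nu}$ and $\alpha=\min(T^{-1+\nu}\Theta^{-2},\Theta T^{-\delta})$;
\item[(b)] $\alpha=\Theta\asymp T^{-1/3-\delta}$.
\end{enumerate}
\end{proposition}

\subsection{Poisson summation and lattice lines}
Suppose that $T^{1/3}\le X\le T^2$ and $\log T\le Y\le X^{1/4}$, and put $K=X/Q$. We use coordinates $v=Q(x+iy/Y)$ on the rectangle $\cU=\{1/4\le x\le4,\ |y|\le2\}$. Call a function $G$ \emph{$\beta$-adapted} if it is supported where $1/3\le x\le3$, $|y|\le1$ and $\im v\ll\beta Q$, and if
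\[
\partial_{\re v}^{\,i}\partial_{\im v}^{\,j}G\ll Q^{-i}(\beta Q)^{-j}.
\]
Call a phase $F$ \emph{normal} if on $\cU$
\begin{equation}\label{eq:normal}
F=\pm X\Big(\frac1x-\frac{y^2}{Y^2x^3}+o(Y^{-2})\Big),
\end{equation}
where the error estimate also holds for each derivative in $x,y$. We consider two situations, each with an associated direction $\vartheta$.
\begin{enumerate}
\item[(I)] $F(v)=2T\log|1+h/v|$, where $1\ll|h|\le QT^{-1/10}$ and $\im h\ll\beta Q$. Here $X=2T|h|/Q$, $Y=\log T$, and $\vartheta$ is any direction with $\vartheta=-\arg h+O(\beta)$.
\item[(II)] $F$ is normal, $\beta=1/Y$ and $\vartheta=0$.
\end{enumerate}
Taylor expansion shows that the phase in (I) is normal if the direction of $h$ is $o(Y^{-2})$.

\begin{lemma}\label{lem:poisson}
In either situation, let $G$ be $\beta$-adapted and let $J\ge1$. Let $e\in\Lambda^*$ be primitive, with $\arg e=\vartheta+O(J/(K|e|))$. Put $N=K/|e|$, and suppose $1\lle N$. Then, uniformly in $k_0\in\mr^2$,
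\begin{equation}\label{eq:poisson}
\sum_{v\in\Lambda}G(v)e^{i(F(v)-k_0\cdot v)}\lle(\beta X+X^{1/2})+\frac{QJN}K.
\end{equation}
If in addition $F$ is normal, the direction of $e$ is $O(1/Y)$, and $N\ge T^\mu$, then the right side may be multiplied by $N^{-c(\mu)}$.
\end{lemma}

\begin{proof}
If $\beta<X^{-1/2}$, Fourier inversion in $\im v$ writes $G$ as a superposition, of bounded total mass, of $X^{-1/2}$-adapted functions times linear phases. The linear phases only change $k_0$. So we may assume $\beta\ge X^{-1/2}$.

In both situations we have on $\cU$
\[
|\nabla F(v)-\nabla F(v')|\asymp XQ^{-2}|v-v'|,\qquad\nabla^jF\ll XQ^{-j}Y^{j-2}\quad(j\ge2).
\]
For (I) this is read off from $\overline{\nabla F}=-2Th/(v(v+h))$. For (II), note that the Hessian is $\pm2XQ^{-2}x^{-3}(\operatorname{diag}(1,-1)+o(1))$. Let $k\mapsto v(k)$ be the inverse of $\nabla F$.

By Poisson summation, our sum is $\sum_{k\in k_0+\Lambda^*}\int G(v)e^{i(F(v)-k\cdot v)}dv$. On the scale $QX^{-1/2}$, the functions $G$ and $\nabla^2F$ have bounded derivatives. Integration by parts therefore lets us discard all $k\notin\nabla F(\cU)$, and insert a smooth cutoff to $|v-v(k)|\le T^\varepsilon QX^{-1/2}$ in the other integrals. Substitute $v=v(k)+v'$ and take the sum over $k$ inside. Up to a negligible error, our sum is
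\begin{equation}\label{eq:dual}
\lle\frac{Q^2}X\max_{|v'|\lle QX^{-1/2}}\Big|\sum_{k\in k_0+\Lambda^*}G(v(k)+v')\,e^{iF(v(k)+v')-ik\cdot(v(k)+v')}\Big|.
\end{equation}

The contributing $k$ lie in a rectangle with axis in the direction $\vartheta$, of length $O(K)$ and width $\lle\beta K$. For (I) this holds because $\nabla F$ has direction $\arg v+\arg(v+h)-\arg h$. For (II) it is clear from \eqref{eq:normal}. Now $k_0+\Lambda^*$ is covered by lines parallel to $e$ with spacing $\gg1/|e|$. The number of these lines that meet the rectangle is $\lle\beta K|e|+J$, and each contains $\lle N$ of its points. As $Q^2/X=Q/K$, this proves \eqref{eq:poisson}.

For the last assertion we find cancellation along each line. Write $k=K(\xi_1+i\xi_2/Y)$. By \eqref{eq:normal}, the equation $k=\nabla F(v)$ reads
\[
\xi_1=\mp x^{-2}+O(Y^{-2}),\qquad\xi_2=\mp2yx^{-3}+o(1).
\]
Hence $x$ and $y$ have bounded derivatives as functions of $(\xi_1,\xi_2)$, and the phase in \eqref{eq:dual} is $\pm X(2|\xi_1|^{1/2}+o(1))$, again with all derivatives. A step $k\mapsto k+e$ changes $\xi_1$ by $\asymp1/N$ and $\xi_2$ by $O(1/N)$. So along each line the $j$th derivative of the phase has size $\asymp XN^{-j}$.

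The amplitude has bounded variation along each line. In (II) it has bounded derivatives in $(\xi_1,\xi_2)$. In (I) the real and imaginary parts of $v(k)$ are algebraic functions of bounded degree, so they are monotone on $O(1)$ pieces. Partial summation and Lemma \ref{lem:vdc} bound the sum along each line by $O(N^{1-c(\mu)})$.
\end{proof}

We call $\beta X+X^{1/2}$ the \emph{primary} term in \eqref{eq:poisson}, and $QJN/K$ the \emph{secondary} term. The secondary term is large when $\vartheta$ is close to the direction of a short vector. The next lemma shows that this is rare.

\begin{lemma}\label{lem:count}
Let $\mathcal F\subset\Lambda$ consist of vectors of length $\asymp R\lle K$, with directions in an arc of length $\Omega$. Let $J\ge1$ and $J\lle N\ll K$, and fix an angle $t$ and a sign. Suppose that for each $h\in\mathcal F$ there is a primitive $e\in\Lambda^*$ with
\[
|e|\asymp K/N,\qquad\arg e=t\pm\arg h+O(JN/K^2).
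\]
Then $N\,\#\mathcal F\lle JR(N+\Omega K)$.
\end{lemma}

\begin{proof}
By (L2), the number of possible $e$ is $\lle n_1=1+\Omega K^2/N^2$. Consider the vectors $h=dh_0$ with $h_0$ primitive and $d\asymp D\ll R$. Again by (L2), the number of possible $h_0$ is $\ll1+\Omega R^2/D^2$, and it is also $\lle n_1(1+JNR^2/(KD)^2)$. Using a geometric mean, it is therefore
\[
\lle1+\frac{\Omega KR}{ND}+n_1\frac{JNR^2}{K^2D^2}.
\]
Multiply by $ND$ and sum over dyadic $D$.
\end{proof}

We record a special case. In situation (I), let $h$ run over $\Lambda$. Then $K=2T|h|/Q^2$, so $|h|\lle K$. Take $J=1$ and $\vartheta=-\arg h$, and choose $e$ by (L3) with $P=K+O(1)$. Lemma \ref{lem:count}, applied in dyadic ranges, bounds the sum of the secondary terms:
\begin{equation}\label{eq:secondary}
\sum_{0<|h|\ll R_0}\frac{QN}K\lle QR_0.
\end{equation}

\subsection{Differencing}\label{sec:diff}
We begin the proof of Proposition \ref{prop:sectors}. Let $W=T^{-\nu}/\Theta$ in case (a), and $W=T^{1/3}$ in case (b). Put $\beta=\min(\Theta,\alpha W)$, so that $\beta\ge\alpha$. In both cases
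\begin{equation}\label{eq:par1}
\Theta W\ll T^{-\nu},\qquad\alpha W\ll T^{-\delta},\qquad\frac\beta{\Theta W}\gg T^{-2/5-2\nu}.
\end{equation}
Also $\alpha\Theta T/W\ll T^{2\nu}$ and $\alpha\Theta/\beta^2\ll T^{6\nu}$, which together give
\begin{equation}\label{eq:par2}
\frac{\alpha\Theta}\beta\Big(\frac{\beta T}W+\Big(\frac TW\Big)^{1/2}\Big)\ll T^{4\nu}.
\end{equation}

Let $B_t$ be the rectangle centered at $0$ with half-sides $CQ$ in the direction $t$ and $C\alpha Q$ across it, where $C$ is a large constant. Call $t$ \emph{degenerate} if the points of $B_t\cap\Lambda$ are collinear. Then $S(t)$ is a sum over a single ray. By \eqref{eq:ray} and (L2), such $t$ contribute to $\alpha^{-1}\int|S(t)|^2dt$ an amount
\[
\ll\sum_{P\ll Q\text{ dyadic}}(1+\Theta P^2)\min(P^{-2},T^{-2c_0})\lle T^{-2c_0}+\Theta.
\]

Cover the range $t\ll\Theta$ by $O(\Theta/\beta)$ nonnegative bumps $\chi((t-t_0)/\beta)$, with $t_0\in\beta\mz$. Let $\cH=\cH(t_0)$ be the set of lattice points in the rectangle centered at $0$ with half-sides $Q/W$ in the direction $t_0$ and $\alpha Q$ across it. By (L1),
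\[
\frac\alpha{\#\cH}\ll\min\Big(\alpha,\frac W{Q^2}\Big),\qquad\#(\cH-\cH)\ll\#\cH.
\]
If $t-t_0\ll\beta$, $h\in\cH$ and $A_t(v+h)\ne0$, then $v\in B_t$. For nondegenerate $t$ there are $O(\alpha Q^2)$ such $v$, so Cauchy's inequality gives
\begin{equation}\label{eq:weyl}
|S(t)|^2\ll\frac\alpha{(\#\cH)^2}\sum_{v\in\Lambda}\Big|\sum_{h\in\cH}A_t(v+h)\Big|^2.
\end{equation}
The right side is nonnegative, so we may integrate it against the bump over all $t$. After opening the square, it remains to bound
\begin{equation}\label{eq:goal}
\sum_{t_0}\frac\alpha{\#\cH}\sum_{h\in\cH-\cH}\Big|\sum_{v\in\Lambda}G_{t_0,h}(v)\,|1+h/v|^{2iT}\Big|.
\end{equation}
Here $G_{t_0,h}(v)$ is the product of the two values of $\omega$ and of
\[
\int\chi\Big(\frac{\arg v-\alpha\tau-t_0}\beta\Big)\eta(\tau)\,\overline\eta\Big(\tau+\frac{\arg(1+h/v)}\alpha\Big)d\tau.
\]
On its support, $\arg(1+h/v)$ and its derivatives in $\log|v|$ are $O(\alpha)$. The derivatives involving $\arg v$ are $O(1/W)$, and $1/W\le\alpha/\beta$. Thus, after rotation by $t_0$, the function $G_{t_0,h}$ is $\beta$-adapted. For $h\ne0$ we are in situation (I), with $X\ll T/W$. In the original coordinates the associated direction is
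\begin{equation}\label{eq:direction}
\vartheta=2t_0-\arg h+O(\beta).
\end{equation}

\subsection{Summing over the shifts}
The support of $A$ contains $O(\Theta Q^2+Q)$ lattice points. So the terms of \eqref{eq:goal} with $h=0$ contribute
\begin{equation}\label{eq:diagonal}
\ll\min(\alpha,W/Q^2)(\Theta Q^2+Q)\le\Theta W+(\alpha W)^{1/2}\ll T^{-\nu}.
\end{equation}

Call $h\ne0$ \emph{short} if $|h|\le R_0=T^{-\delta/2}\beta Q/(\Theta W)$, and \emph{long} otherwise. For short $h$ we use \eqref{eq:poisson} with $J=1$. Now $X\ll T^{1-\delta/2}/W$, so by \eqref{eq:par2} the primary terms contribute $\lle T^{4\nu-\delta/4}$. By \eqref{eq:secondary}, the secondary terms contribute
\[
\lle\frac\Theta\beta\cdot\frac W{Q^2}\cdot QR_0=T^{-\delta/2}.
\]

Next let $h$ be long, with $|h|\asymp R$. By \eqref{eq:par1} we have $K\asymp TR/Q^2\ge T^{1/11}$. The direction of $h$ differs from $t_0$ by
\begin{equation}\label{eq:angle}
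\ll\alpha Q/R\ll T^{\delta/2}\max(\alpha W,\Theta)\ll T^{-\delta/2}.
\end{equation}
Hence the phase is normal. Put
\[
c_1=\tfrac1{22}c(\tfrac1{22}),\qquad\mu=\tfrac14\min(c_1,\delta/2),\qquad J=T^\mu.
\]
Choose $e$ by (L3) with $P=K/J$. Then $N\ge T^\mu$, and the second part of Lemma \ref{lem:poisson} applies. By \eqref{eq:par2}, the primary terms contribute $\lle T^{4\nu-\mu c(\mu)}$.

To treat the secondary terms, we divide the pairs $(t_0,h)$ into $O(Q/(RW))$ families, each of the kind considered in Lemma \ref{lem:count}. If $\beta=\Theta$, there are $O(1)$ values of $t_0$. Each gives one family, in which we take $\vartheta=2t_0-\arg h$. If $\beta=\alpha W$, we fix the integer $j$ for which $t_0-\arg h\in[j\beta,(j+1)\beta)$. By \eqref{eq:angle} there are $O(Q/(RW))$ choices of $j$. Given $j$, the vector $h$ determines $t_0$, and \eqref{eq:direction} allows us to take $\vartheta=\arg h+2j\beta$. In either case $\Omega\ll T^{-\delta/2}$.

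Consider a dyadic range of $N$. If $N\le K^{1/2}$ then $N/K\le T^{-c_1}$. Otherwise $N\ge T^{1/22}$, and Lemma \ref{lem:poisson} saves a factor $T^{-c_1}$. By Lemma \ref{lem:count}, the secondary terms therefore contribute
\[
\lle\frac W{Q^2}\cdot\frac Q{RW}\cdot J^2QR\,(T^{-c_1}+T^{-\delta/2})\ll T^{-2\mu}.
\]
All these contributions are $\lle T^{-\nu}$ once $\nu$ is small enough in terms of $\delta$. This proves Proposition \ref{prop:sectors}.

\section{The glancing waves}\label{sec:glancing}
We now prove Proposition \ref{prop:glancing}. Let $\delta$ be a small absolute constant, to be fixed in Section \ref{sec:curved}. Let $\nu$ be given by Proposition \ref{prop:sectors}, and put $\Theta_0=T^{-1/5+\nu}$.

\subsection{Reduction to a thin sector}
Insert \eqref{eq:afe} along the parallel curve at distance $n$, and define $r$ and $\phi$ using the frame of that curve. Let $\eta_0$ be a weight supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Separate off the waves with $\phi$ near $j\pi/2$ by means of the cutoffs $\eta_0((\phi-j\pi/2)/\Theta_0)$.

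For the remaining waves, $\sigma=|\sin2\phi|\gg\Theta_0$. By \eqref{eq:ode}, the phase in their Fourier transform has derivative $-\xi\mp Ta\cos2\phi$, where $a=1+O(\theta_0^2)$. For $|\xi|\ge T(1-2\theta_0^2)$ this has size $\gg T\sigma^2+\big||\xi|-T\big|$. For $j\ge2$ the $j$th derivative of the phase is $O(T\sigma^{3-j})$, and each derivative of the amplitude costs $O(1/\sigma)$. Since $T\sigma^3\gg T^{2/5}$, integration by parts shows that these waves contribute negligibly.

The four glancing directions are permuted by $v\mapsto-v$ and by reversing the curve. By Plancherel's theorem, it therefore suffices to prove that on a compact arc of a unit speed curve
\begin{equation}\label{eq:sectorbound}
\int\Big|\sum_v\eta_0(\phi/\Theta_0)\,r^{-1-2iT}V(r)\Big|^2ds\ll|\zeta(1+2iT)|^2.
\end{equation}

Apply a smooth dyadic partition to $r$. For each $s$, the vectors in the sector with $r\ll T^{1/20}$ lie on a single ray, because two distinct such rays make an angle $\gg T^{-1/10}$. By \eqref{eq:fullray} and \eqref{eq:ray}, their sum is $O(|\zeta(1+2iT)|)$. It remains to save a power of $T$ in each range $r\asymp Q$, where $T^{1/20}\le Q\lle T^{1/2}$.

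Put $\kappa_0=T^{-5\delta}$, and cover the arc by nonnegative bumps $\chi_1(s)$ of length $\kappa_0$. Call a bump \emph{curved} if $|\kappa|\ge\kappa_0$ within distance $\kappa_0$ of its support. Otherwise call it \emph{flat}; then $\kappa\ll\kappa_0$ on its support. Split $\eta_0(\phi/\Theta_0)$ into a central piece $\eta_0(\phi/\Theta_*)$ and dyadic pieces on which $\pm\phi\asymp\Theta$, with $\Theta_*\le\Theta\le\Theta_0$. Here we take
\[
\Theta_*\asymp T^{-1/3-\delta}\ \text{ for flat bumps},\qquad\Theta_*\asymp T^{-1/3+\delta}\ \text{ for curved bumps}.
\]
Each piece has the form $U(s)=Q^{-1}\sum_vA(v(s))$, with $A$ as in \eqref{eq:A}. We shall show that
\begin{equation}\label{eq:piece}
\int\chi_1(s)|U(s)|^2ds\lle\kappa_0T^{-\nu}.
\end{equation}
This implies \eqref{eq:sectorbound}.

\subsection{The dyadic pieces and the flat central piece}
Consider a dyadic piece, and define $\alpha$ as in Proposition \ref{prop:sectors}(a). Open the square in \eqref{eq:piece}. A pair of vectors $r_1e^{i\phi_1}$, $r_2e^{i\phi_2}$ has the phase $2T\log(r_2/r_1)$. By \eqref{eq:ode} its derivative is
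\[
2T\sin(\phi_1+\phi_2)\sin(\phi_1-\phi_2),
\]
which has size $T\Theta|\phi_1-\phi_2|$. Also by \eqref{eq:ode}, all derivatives of $\phi_1-\phi_2$ are $O(|\phi_1-\phi_2|)$. Moreover $\phi_i^{(j)}\ll\Theta\ell^{-j}$ with $\ell=\Theta$. On a flat bump with $\Theta\le\kappa_0^2$, this last bound holds with $\ell=\Theta/\kappa_0$.

Where $|\phi_1-\phi_2|\ge\alpha$, each integration by parts thus saves $T\Theta\ell\alpha$. This is at least $T^\nu$ if $\alpha=T^{-1+\nu}\Theta^{-2}$. Otherwise $\alpha=\Theta T^{-\delta}$ and $\Theta^3\le T^{-1+2\delta}$. The bump is then flat, and the saving is $T^{1-\delta}\Theta^3/\kappa_0\gg T^\delta$.

Choose real weights $\eta_1,\eta_2$, with $\eta_1$ supported in $[-1,1]$, $\int\eta_1=1$, and $\eta_2=1$ on $[-2,2]$. The function
\[
\frac1\alpha\int\eta_1\Big(\frac{\phi_1-t}\alpha\Big)\eta_2\Big(\frac{\phi_2-t}\alpha\Big)dt
\]
is a weight in $(\phi_1-\phi_2)/\alpha$, equal to $1$ for $|\phi_1-\phi_2|\le\alpha$. So we may insert it at negligible cost. This replaces $|U(s)|^2$ by $\alpha^{-1}\int S_1(t)\overline{S_2(t)}\,dt$, where $S_1$ and $S_2$ are sums of the kind in Section \ref{sec:sectors} for the lattice $\mz^2g(s)$. Cauchy's inequality and Proposition \ref{prop:sectors}(a) give \eqref{eq:piece}.

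For the central piece on a flat bump, take $\alpha=\Theta=\Theta_*$. Then $U(s)=\alpha^{-1}\int S_1(t)\,dt$, where the range of integration has length $O(\alpha)$. So \eqref{eq:piece} follows from Proposition \ref{prop:sectors}(b).

\subsection{The curved central piece}\label{sec:curved}
Now $\Theta\asymp T^{-1/3+\delta}$. For a single value of $s$, the dual sum may be too short to show any cancellation. However, the sector turns as $s$ varies, and we use this to form a longer dual sum. Put
\[
Z=\kappa_0^{-10},\qquad\ell=Z^{-20},\qquad W=\ell/\Theta.
\]
Let $\chi_2\ge0$ be a bump of length $\ell$ centered at a point $s_0$ in the support of $\chi_1$. It is enough to show that $\int\chi_2|U|^2ds\lle\ell T^{-\delta}$.

We argue as in Section \ref{sec:diff}, with $\alpha=\beta=\Theta$ and $t=0$. If $t=0$ is degenerate for $\mz^2g(s)$, then $U(s)\ll T^{-c_0}$ by \eqref{eq:ray}. Otherwise $U(s)\ll\Theta Q$ trivially, so we may assume $\Theta Q\ge T^{-\delta}$. Let $\cH$ be the set of $h\in\mz^2$ with $|\re h(s_0)|\le Q/W$ and $|\im h(s_0)|\le\Theta Q$. Since $\ell=\Theta W$, the same bounds hold for $h(s)$, up to constants, on the support of $\chi_2$. As in \eqref{eq:weyl}, we are left with
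\begin{equation}\label{eq:goal2}
\frac\Theta{\#\cH}\sum_{h\in\cH-\cH}\Big|\int\chi_2(s)\sum_{v\in\mz^2}A(v(s))\overline{A(v(s)+h(s))}\,ds\Big|.
\end{equation}
As in \eqref{eq:diagonal}, the term $h=0$ contributes $O(\ell(\Theta W)^{1/2})=O(\ell Z^{-10})$.

Next suppose $0<|h(s_0)|\le Z^3\Theta Q$. There are $O(T^\delta Z^3\Theta^2Q^2)$ such $h$, which is $O(T^\delta Z^{-17}\#\cH)$. For each $s$ we apply \eqref{eq:poisson} in situation (I), with $J=1$ and $X\ll T\Theta Z^3$. The primary terms contribute
\[
\lle\ell\,T^\delta Z^{-17}\cdot T\Theta^3Z^3\ll\ell Z^{-13}.
\]
By \eqref{eq:secondary}, the secondary terms contribute $\lle\ell Z^3\Theta W=\ell Z^{-17}$.

Finally suppose $|h(s_0)|>Z^3\Theta Q$, so that the direction of $h(s_0)$ is $O(Z^{-3})$. Put $X=2T|h(s_0)|/Q$. Then $X\ll T\Theta Z^{20}$ and $K=X/Q\ge T^{1/6}$. Write $v(s_0)=Q(x+iy/Z)$, and let $\phi_0$ be its argument.

In the integral over $s$, we take $\tau=\arg v(s)$ as the new variable; thus $\tau\ll\Theta$. By \eqref{eq:ode}, $\arg v(s)$ is a smooth function of $(s,\phi_0)$. Its $s$-derivative has size $\gg\kappa_0$ as long as it is itself $O(1/Z)$. So for $\phi_0\ll1/Z$ the implicit function theorem gives $s=s(\phi_0,\tau)$, with
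\[
s-s_0\ll(Z\kappa_0)^{-1},\qquad\partial_{\phi_0}^js\ll\kappa_0^{-2j}.
\]
Consequently $s-s_0$ and all its derivatives in $(x,y)$ are $O(Z^{-4/5})$ on $\cU$. The integral in \eqref{eq:goal2} becomes
\begin{equation}\label{eq:tau}
\int_{\tau\ll\Theta}\sum_{v\in\mz^2g(s_0)}G_\tau(v)e^{iF_\tau(v)}d\tau,\qquad F_\tau=2T\log\Big|1+\frac{h(s)}{v(s)}\Big|.
\end{equation}

Here $G_\tau$ is supported where $\phi_0\ll\ell$. It is $O(Z)$, and each derivative in $v/Q$ costs at most $Z^{21}$. For the factor involving $\arg(v(s)+h(s))/\Theta$, this uses $h(s)/v(s)\ll\Theta Z^{20}$. By Fourier inversion, $G_\tau$ is a fixed $(1/Z)$-adapted function times a superposition of linear phases of total mass $Z^{O(1)}$, with an absolute implied exponent.

We claim that $F_\tau$ is normal with $Y=Z$. Let $P=g_1g_1^{\mathsf T}$, where $g_1=g(s_0)^{-1}g(s)$. The formula for $g^{-1}g'$ gives
\[
P=I+(s-s_0)\operatorname{diag}(1,-1)+O((s-s_0)^2).
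\]
Thus $P_{11},P_{22}=1+O(Z^{-4/5})$ and $P_{12}=O(Z^{-8/5})$. With $q=y/(xZ)$, we obtain
\begin{align*}
2T\re\frac{h(s)}{v(s)}&=\pm\frac Xx\Big(\frac{P_{11}+qP_{12}}{P_{11}+2qP_{12}+q^2P_{22}}+O(Z^{-3})\Big)\\
&=\pm\frac Xx\big(1-q^2+O(Z^{-13/5})\big).
\end{align*}
This differs from $F_\tau$ by $O(X/W)$. All these estimates hold with their derivatives in $(x,y)$, so the claim follows.

We are therefore in situation (II). Choose $e$ by (L3) with $|e|\le Z$, and take $J=K/Z$. Then $N\ge K/Z\ge T^{1/7}$, and Lemma \ref{lem:poisson} bounds the sum in \eqref{eq:tau} by $Z^{O(1)}XT^{-c_2}$, where $c_2=c(1/7)/8$. These $h$ contribute to \eqref{eq:goal2} at most
\[
Z^{O(1)}\,T\Theta^3\,T^{-c_2}=T^{O(\delta)-c_2}.
\]
Since $c_2$ and the implied constant are absolute, this is $O(\ell T^{-\delta})$ once $\delta$ is small enough. This proves \eqref{eq:piece} in the last remaining case, and with it Proposition \ref{prop:glancing}.

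\end{document}
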